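\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Rev}{\text{\normalfont\scshape Rev}}
\newcommand{\CRev}{\text{\normalfont\scshape CRev}}
\newcommand{\Split}{\text{\normalfont\scshape Split}}
\newcommand{\Opt}{\text{\normalfont\scshape Opt}}
\newcommand{\Fee}{\text{\normalfont\scshape Fee}}
\newcommand{\One}{\text{\normalfont\scshape One}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\ind}{\mathbf{1}}

\begin{document}

\title{Approximate Revenue Maximization under\\ Arbitrary Feasibility Constraints}
\author{Claude}
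\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
When each buyer has one private value, Myerson's auction maximizes revenue
however the seller is constrained. When buyers have independent values for
$k$ goods, constant-factor results have required special structure, such as
limited supplies or matroids, in the constraint that links the buyers. We
treat \emph{every} downward-closed constraint.

For additive buyers, and so in particular for unit demand, the optimal
revenue is at least $10\%$ of Myerson's revenue in the market where each
value belongs to a separate bidder, and at most $\ln k+5$ times that revenue.
For subadditive buyers, we determine the optimal revenue up to a constant
factor by a welfare-maximization formula.

The proof yields an algorithm. For additive buyers with values in $[0,1]$,
given an oracle that maximizes welfare, an exactly Bayesian incentive
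compatible mechanism earns $10\%$ of the optimal revenue, less $\varepsilon$,
in expected time polynomial in $1/\varepsilon$ and the numbers of buyers,
goods, and values per good.
\end{abstract}

\tableofcontents

\section{Introduction}\label{s:intro}

Consider a seller who can serve only certain groups of buyers: those whose
transmissions do not interfere, say, or whose jobs fit on the available
machines. Assume only that the constraint is \emph{downward closed}, so that
withdrawing a service never makes an allocation infeasible. If each buyer
wants one particular service and the values are independent, Myerson (1981)
tells the seller what to do: convert values into virtual values, and serve
the feasible group with the largest total. The form of the constraint plays
no role, and an algorithm that maximizes welfare will also maximize revenue.

Now let each buyer have independent values for $k$ goods, and let the
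constraint specify which buyer--good pairs can be served together. Write
$\Rev$ for the optimal revenue under Bayesian incentive compatibility. A
natural yardstick, due to Chawla, Hartline, and Kleinberg (2007), is the
\emph{market of copies}: keep the constraint, but replace each buyer by $k$
separate bidders, one for each good. Myerson's theorem gives its revenue,
$\CRev$. A real buyer can coordinate his $k$ reports, and this may hurt the
seller.

\begin{example}\label{ex:less}
One buyer may receive at most one of two goods. Each value is $2$ with
probability $1/4$ and $1$ otherwise. The virtual values are $2$ and $2/3$,
so $\CRev=20/16$. However, $\Rev=19/16$.\footnote{If type $(1,1)$ gets the
goods with probabilities $q_1,q_2$, then types $(2,1),(1,2),(2,2)$ must be
left payoffs of at least $q_1,q_2,q_1+q_2$. The revenue is thus at most
$(14+5(q_1+q_2))/16$. Prices $1$ and $2$ attain $19/16$.}
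\end{example}

The comparison can also go the other way, by a large factor.

\begin{example}\label{ex:project}
The seller carries out one of $k$ projects and admits any subset of $n$
buyers to it. Every value $W$ satisfies $\PP[W\ge w]=1/w$ for $w=1,\dots,k$.
For large $n$ the copies yield about $1$ per buyer. If instead the seller
picks the project by lottery and sells admission in advance, he collects
about $\ln k$ per buyer (see Section~\ref{s:log}).
\end{example}

The usual way to handle many buyers is to visit them one after another and
offer prices. For a general constraint this fails even when $k=1$.

\begin{example}[Babaioff, Immorlica, and Kleinberg 2007]\label{ex:groups}
There are $\ell^{\ell}$ groups of $\ell$ buyers, and all the buyers served
must belong to one group. Each value is $1$ with probability $1/\ell$ and $0$
otherwise. With probability at least $1-1/e$ some group has only $1$s, so the
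optimal revenue is at least $(1-1/e)\ell$. A sequential mechanism commits to
a group with its first sale, and earns at most $2$.
\end{example}

What, then, is the optimal revenue under a general constraint, and can a
fixed fraction of it be obtained efficiently? Chawla, Hartline, Malec, and
Sivan (2010) gave an answer for unit-demand buyers under matroid-like
constraints. They left open both the treatment of other constraints and the
search for a reasonably tight upper bound without unit demand. We answer
these questions for Bayesian incentive compatible mechanisms. Throughout,
the constraint is an arbitrary downward-closed family, and the values are
independent and have finite supports.

We first show that the loss in Example~\ref{ex:less} is always bounded.
Unit demand, and any other restriction on a single buyer, is treated as part
of the constraint.

\begin{maintheorem}\label{th:A}
For additive buyers and every downward-closed constraint, the optimal revenue
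is at least $10\%$ of the revenue from the copies:
\[
\Rev\ge\tfrac1{10}\,\CRev .
\]
\end{maintheorem}

In the other direction, Example~\ref{ex:project} is asymptotically the
extreme case.

\begin{maintheorem}\label{th:B}
For additive buyers and every downward-closed constraint,
\[
\Rev\le(\ln k+5)\,\CRev .
\]
The ratio can be $(1-o(1))\ln k$, even with unit demand.
\end{maintheorem}

To close this logarithmic gap we need a finer benchmark. Give each good of
each buyer a score that is nondecreasing in its value, and call the buyer's
highest-scoring good his \emph{top} good. Count the top good at its virtual
value and the remaining goods at their full value, and maximize the total
over the feasible allocations. Let $\Split$ be the expected maximum, under
the scores that make it smallest. Our main structural result is:

\begin{maintheorem}\label{th:C}
For subadditive buyers and every downward-closed constraint,
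\[
\tfrac1{10}\,\Split\le\Rev\le4\,\Split .
\]
For additive buyers the factor $4$ can be replaced by $1$.
\end{maintheorem}

Finally, we turn this into a reduction from revenue to welfare. A
\emph{welfare oracle} receives nonnegative weights on the buyer--good pairs
and returns a feasible allocation of maximum weight.

\begin{maintheorem}\label{th:D}
Let there be $n$ additive buyers, with values in $[0,1]$ and explicitly
listed distributions, and a downward-closed constraint given by a welfare
oracle. For every $\varepsilon>0$ there is a Bayesian incentive compatible
and individually rational mechanism with revenue at least
\[
\tfrac1{10}\,\Rev-\varepsilon ,
\]
whose expected number of arithmetic operations and oracle calls is polynomial
in $n$, $k$, $1/\varepsilon$, and the largest support of a single value.
\end{maintheorem}

The argument grows out of the two-good decomposition of Hart and Nisan
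(2017). They split the type space according to which good is worth more, and
treat the larger good by a one-good ``marginal mechanism.'' The smaller good
is counted at its full value, which is affordable because two independent
goods are rarely both large. We make the same split, but measure the size of
a set of goods by the surplus it gives the buyer after he pays for his effect
on the others. The bound for the smaller goods then survives for any number
of goods and any constraint. A second ingredient, a reduction to one buyer
that works in the dual program, takes the place of sequential selling.

Section~\ref{s:prelim} sets up the model and the benchmarks, and
Section~\ref{s:reduction} gives the reduction to one buyer. The decomposition
appears in Section~\ref{s:upper}, and the matching lower bound, with the
proofs of Theorems~\ref{th:A} and~\ref{th:C}, in Section~\ref{s:lower}.
Theorems~\ref{th:B} and~\ref{th:D} are proved in Sections~\ref{s:log}
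and~\ref{s:alg}. Section~\ref{s:additional} has consequences for revenue
monotonicity and cartels, and Section~\ref{s:open} lists open problems. Two
standard proofs and a summary table are in the Appendix.

\subsection{Literature}\label{s:lit}

For one additive buyer the copies revenue is the revenue from separate
selling. Hart and Nisan (2017) showed that it is within $O(\log^2k)$ of the
optimum, and Li and Yao (2013) improved this to $O(\log k)$. Babaioff,
Immorlica, Lucier, and Weinberg (2020) obtained a constant factor by adding
bundling, and Rubinstein and Weinberg (2015) extended this to a subadditive
buyer. Giannakopoulos and Hahn (2026) and Jin and Lu (2026) sharpen some of
the one-buyer bounds.

For many buyers linked by limited supplies, constant factors are due to Yao
(2015), Cai, Devanur, and Weinberg (2016), Chawla and Miller (2016), Cai and
Zhao (2017), and, for all subadditive buyers, Cai, Chen, and Wu (2023). For
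unit demand under matroid-like constraints, see Chawla, Hartline, Malec, and
Sivan (2010), Kleinberg and Weinberg (2012), and Chawla, Malec, and Sivan
(2015). Alaei (2014) reduces many buyers to one by relaxing the supplies to
hold in expectation. Alaei, Fu, Haghpanah, and Hartline (2013) allow general
constraints on which buyers are served, but not on which goods they get.
Sequential methods lose polylogarithmic factors under general constraints
(Rubinstein 2016), and by Example~\ref{ex:groups} they cannot give a constant.

Cai, Daskalakis, and Weinberg (2012) reduce revenue to welfare under
arbitrary constraints, with almost no loss. Their running time is polynomial
in the number of \emph{types}, and hence exponential in $k$. Whether
independence allows a better dependence on $k$ was left open; see Kothari,
Mohan, Schvartzman, Singla, and Weinberg (2019), who treat one unit-demand
buyer. Cai, Oikonomou, and Zhao (2022) compute constant-factor mechanisms in
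polynomial time when the buyers are linked only by supplies. We know of no
earlier constant-factor form of Theorem~\ref{th:A}, \ref{th:C},
or~\ref{th:D} for general constraints.

Several of our tools are borrowed. The duality framework and the benchmark
behind $\Split$, with its upper bound, are those of Cai, Devanur, and
Weinberg (2016). The upper bound for subadditive buyers adapts the discounting
argument of Rubinstein and Weinberg (2015) and Cai and Zhao (2017). What is
new in Theorem~\ref{th:C} is that the benchmark is always attainable up to a
constant. Bounding every dual solution from below is also the strategy of
Bergemann, Cai, Wang, Wu, and Xu (2026), for gains from trade. Our two
one-buyer mechanisms are close to those that Cai and Zhao (2019) use for a
seller with private costs. Lemma~\ref{l:smaller} uses the stopping argument
of Hoffmann-J{\o}rgensen (1974), and Section~\ref{s:log} uses the quantile
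ranking of Eden, Feldman, Friedler, Talgam-Cohen, and Weinberg (2017). The
algorithm uses online gradient ascent (Zinkevich 2003), and obtains exact
incentives from Bernoulli factories, following Dughmi, Hartline, Kleinberg,
and Niazadeh (2021) and Bhawalkar, Mertzanidis, Mohan, and Psomas (2024).

\section{Preliminaries}\label{s:prelim}

\subsection{The Model}

There are $n$ buyers and a set $K=\{1,\dots,k\}$ of goods. An
\emph{allocation} is a profile $(S_1,\dots,S_n)$ of subsets of $K$. The sets
need not be disjoint: all restrictions, including supplies, are expressed by
a nonempty family $\F$ of feasible allocations. It is \emph{downward closed}:
replacing any $S_i$ by a subset preserves feasibility.

Buyer $i$ has a private type $X_i=(X_{i1},\dots,X_{ik})$. The $nk$
coordinates are independent and have finite supports. His value
$v_i(x_i,S)$ for a set $S$ depends only on the coordinates $x_{ij}$ with
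$j\in S$. It is zero for $S=\emptyset$, nondecreasing in $S$, and
subadditive: $v_i(x_i,S\cup S')\le v_i(x_i,S)+v_i(x_i,S')$. Put
$W_{ij}:=v_i(X_i,\{j\})$. The buyer is \emph{additive} if
$v_i(X_i,S)=\sum_{j\in S}W_{ij}$. We drop the index $i$ when discussing one
buyer.

A \emph{one-buyer mechanism} $(q,s)$ assigns to each type $x$ a distribution
$q(x,\cdot)$ over subsets of $K$ and a payment $s(x)\in\mathbb R$. It is
incentive compatible (IC) and individually rational (IR) if, for all $x,x'$,
\begin{equation}\label{eq:ic}
\sum_Sq(x,S)v(x,S)-s(x)\ \ge\ \max\Big\{0,\ \sum_Sq(x',S)v(x,S)-s(x')\Big\}.
\end{equation}
A mechanism for $n$ buyers maps reports to a random allocation in $\F$ and to
payments. Averaging over the other buyers' types gives each buyer a one-buyer
mechanism, and we require each of these to be IC and IR. The largest expected
total payment is $\Rev$.

\subsection{The Benchmarks}

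A \emph{weight} is a function $z:2^K\to\mathbb R$ with $z(\emptyset)=0$. We
identify a vector $y\in\mathbb R^k$ with the weight
$S\mapsto\sum_{j\in S}y_j$. All our random weights take finitely many values.
For independent random weights $Z_1,\dots,Z_n$, put
\[
\Opt(Z):=\E\Big[\max_{(S_1,\dots,S_n)\in\F}\ \sum_iZ_i(S_i)\Big].
\]
This is monotone and positively homogeneous in $Z$, and
$\Opt(Z+Z')\le\Opt(Z)+\Opt(Z')$.

For a nonnegative variable $W$ with finite support, let $\varphi$ be the
positive part of its ironed virtual value. Appendix~\ref{a:virtual} recalls
the definition and proves the following.

\begin{lemma}\label{l:virtual}
{\normalfont(i)} $\varphi$ is nondecreasing, and $0\le\varphi(w)\le w$.

{\normalfont(ii)} For $p$ in the support,
$p\,\PP[W\ge p]\le\E[\varphi(W)\ind_{W\ge p}]$. Equality holds if
$\varphi(p)>0$ and $\varphi(p)>\varphi(w)$ for all $w<p$ in the support.

{\normalfont(iii)} For $c\ge0$,
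$\E[(\varphi(W)-c)^+]=\max_{p\ge0}\,(p-c)^+\,\PP[W\ge p]$.
\end{lemma}

Write $\varphi_{ij}$ also for the random variable $\varphi_{ij}(W_{ij})$, and
$\varphi_i$ for the vector of these. By Myerson's theorem (see Elkind 2007
for finite supports), $\CRev=\Opt(\varphi)$.

A \emph{ranking} $r$ for a buyer consists of nondecreasing functions
$r_1,\dots,r_k$. His \emph{top good} $J$ is the smallest index that maximizes
$r_j(W_j)$. Define the random weights
\[
T(S):=\varphi_J\,\ind_{J\in S},\qquad N(S):=v(X,S\setminus\{J\}),
\]
for the top good and the non-top goods. Then $\Split:=\min\Opt(T+N)$, where
the minimum is over the rankings of all the buyers.

We shall use one standard comparison.

\begin{lemma}\label{l:convex}
Let $Y$ and $Y'$ be random vectors, each with independent, nonnegative,
finitely supported coordinates. Suppose that
$\E[(Y_l-c)^+]\le\E[(Y'_l-c)^+]$ for all $l$ and $c\ge0$. Then
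$\E[f(Y)]\le\E[f(Y')]$ for every convex nondecreasing $f$.
\end{lemma}

\begin{proof}
Replace one coordinate at a time. On a finite subset of $[0,\infty)$, a convex
nondecreasing function of $y$ equals a constant plus a nonnegative
combination of functions $(y-c)^+$ with $c\ge0$.
\end{proof}

\section{The Reduction to One Buyer}\label{s:reduction}

We replace the other buyers and the constraint by a production cost. A
\emph{cost} is a random nondecreasing function $C:2^K\to[0,\infty]$ with
$C(\emptyset)=0$. It takes finitely many values and is independent of the
buyer's type. For a weight $z$, let
\[
G_C(z):=\E_C\Big[\max_{S\subseteq K}\big(z(S)-C(S)\big)\Big].
\]
The function $G_C$ is nonnegative, convex, and nondecreasing, and $G_C(0)=0$.

Suppose that the buyer reports without seeing $C$, and the seller then chooses
a set $S$ that may depend on $C$. Let $\Pi(C)$ be the largest expected profit,
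$\E[s(X)-C(S)]$, subject to \eqref{eq:ic}, where $q$ is averaged over $C$.

A \emph{certificate} for a buyer assigns a weight $\Phi(x,\cdot)$ to each
type $x$ so that
\[
\E[s(X)]\le\E\Big[\sum_Sq(X,S)\,\Phi(X,S)\Big]
\]
for every IC and IR pair $(q,s)$. We regard it as a random weight. The next
lemma is linear programming duality; see Appendix~\ref{a:dual}.

\begin{lemma}\label{l:dual}
{\normalfont(i)} $\Rev\le\Opt(\Phi)$ for all certificates
$\Phi_1,\dots,\Phi_n$, with equality for some.

{\normalfont(ii)} For every cost $C$, $\Pi(C)\le\E[G_C(\Phi)]$ for every
certificate $\Phi$, with equality for some.
\end{lemma}

To see where costs come from, fix a buyer $i$ and random weights for the
others. Let $M(S)$ be the largest total weight that the others can obtain
when $i$ gets $S$, with $M(S)=-\infty$ if $i$ cannot get $S$. By downward
closure $M$ is nonincreasing, so $C(S):=M(\emptyset)-M(S)$ is a cost. If
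buyer $i$ has an independent random weight $Z_i$, then
\begin{equation}\label{eq:slot}
\Opt=\E[M(\emptyset)]+\E[G_C(Z_i)].
\end{equation}

\begin{lemma}[Exchange]\label{l:exchange}
Let $Z_1,\dots,Z_n$ be independent random weights, let
$\mathcal Y_1,\dots,\mathcal Y_n$ be families of random weights, and let
$0<\theta\le1$. Suppose that for every $i$ and every cost $C$ some
$Y\in\mathcal Y_i$ satisfies $\theta\,\E[G_C(Y)]\le\E[G_C(Z_i)]$. Then there
are $Y_i\in\mathcal Y_i$, taken independent, with
$\theta\,\Opt(Y)\le\Opt(Z)$.
\end{lemma}

\begin{proof}
Let $\beta_1,\dots,\beta_n$ be independent Bernoulli variables with mean
$\theta$. For $i=1,\dots,n$ in turn, let $C$ be the cost generated by the
current weights of the other buyers, choose $Y_i$ for this $C$, and replace
$Z_i$ by $\beta_iY_i$. Since $\E[G_C(\beta_iY_i)]=\theta\,\E[G_C(Y_i)]$,
equation \eqref{eq:slot} shows that $\Opt$ does not increase. Finally,
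\begin{equation}\label{eq:thin}
\Opt(\beta_1Y_1,\dots,\beta_nY_n)\ge\theta\,\Opt(Y),
\end{equation}
because we may ignore the $\beta_i$ and use the allocation that is optimal
for $Y$.
\end{proof}

\begin{theorem}\label{th:reduction}
{\normalfont(i)} Let $0<\theta\le1$. Suppose that for every $i$ and $C$ some
$Y\in\mathcal Y_i$ satisfies $\theta\,\E[G_C(Y)]\le\Pi_i(C)$. Then
$\theta\,\Opt(Y)\le\Rev$ for some $Y_i\in\mathcal Y_i$.

{\normalfont(ii)} If $\Pi_i(C)\le\E[G_C(Z_i)]$ for every $i$ and $C$, then
$\Rev\le\Opt(Z)$.
\end{theorem}

\begin{proof}
(i) Take certificates with $\Opt(\Phi)=\Rev$. They satisfy
$\Pi_i(C)\le\E[G_C(\Phi_i)]$ for all $C$, so Lemma~\ref{l:exchange} applies
with $Z=\Phi$.

(ii) Let $\mathcal Y_i$ be the family of certificates of buyer $i$. By
Lemma~\ref{l:dual}(ii), Lemma~\ref{l:exchange} applies with $\theta=1$. It
gives certificates with $\Rev\le\Opt(\Phi)\le\Opt(Z)$.
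\end{proof}

\noindent\textbf{Remarks.} \emph{(a)} The buyers are treated one at a time
only in the analysis. No allocation is made before all reports are in, so
Example~\ref{ex:groups} is no obstacle.

\emph{(b)} This section uses neither subadditivity nor independence across a
buyer's goods.

\section{The Decomposition}\label{s:upper}

Fix a ranking for one buyer, and let $v^+$ be the valuation in which the top
good is additive with the rest:
\[
v^+(X,S):=W_J\,\ind_{J\in S}+N(S).
\]
Subadditivity and monotonicity give $0\le v^+-v\le N$. For an additive buyer
$v^+=v$.

\begin{lemma}[Marginal Mechanism]\label{l:marginal}
$T+N$ is a certificate for a buyer with valuation $v^+$.
\end{lemma}

\begin{proof}
Let $(q,s)$ be IC and IR for $v^+$. Fix a good $j$ and the coordinates
$x_{-j}$. Then $J=j$ exactly when $W_j$ lies in an upper part
$w_1<\dots<w_L$ of its support, possibly empty. On these types define a
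mechanism for good $j$ alone. It allocates $j$ as $q$ does, and it refunds
from $s$ the expected value $v(x,S\setminus\{j\})$ of the other goods
allocated. The value of a given set of other goods does not depend on $x_j$,
so IC and IR carry over.

Let $a_l$ and $\sigma_l$ be its allocation probability and payment, averaged
over the $x_j$ with $W_j=w_l$, and put $a_0=\sigma_0=0$. By IC the $a_l$ are
nondecreasing. By IC for $l\ge2$ and IR for $l=1$, we have
$\sigma_l-\sigma_{l-1}\le w_l(a_l-a_{l-1})$. Since $W_j$ is independent of
$X_{-j}$, the expected payment collected from these types is
\[
\sum_l(\sigma_l-\sigma_{l-1})\PP[W_j\ge w_l]
\le\sum_l(a_l-a_{l-1})\,w_l\,\PP[W_j\ge w_l]
\le\sum_l\PP[W_j=w_l]\,\varphi_j(w_l)\,a_l ,
\]
by Lemma~\ref{l:virtual}(ii) and summation by parts. The right side is the
contribution of $T$, and the refund is the contribution of $N$. Average over
$x_{-j}$ and sum over $j$.
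\end{proof}

\begin{proposition}\label{p:upper}
For all rankings, $\Rev\le\Opt(2T+4N)$. For additive buyers,
$\Rev\le\Opt(T+N)$.
\end{proposition}

\begin{proof}
The additive case follows from Lemmas~\ref{l:marginal} and~\ref{l:dual}(i).

In general, fix a buyer and a cost $C$, and view a mechanism attaining
$\Pi(C)$ as a menu that includes the null option. Each option $d$ has a price
$s(d)$, an expected cost $c(d)$, and a profit $\pi(d)=s(d)-c(d)$. Offer the
same options, at the prices $s^+(d):=s(d)-\pi(d)/2$, to a buyer with valuation
$v^+$. Suppose that a given type chose $d$ before and chooses $d^+$ now.
Writing $v(d)$ for his expected value of an option,
\begin{align*}
v^+(d^+)-s(d^+)+\pi(d^+)/2&\ge v^+(d)-s(d)+\pi(d)/2,\\
v(d)-s(d)&\ge v(d^+)-s(d^+).
\end{align*}
Adding these and using $0\le v^+-v\le N$ gives
\[
\pi(d)/2\le N(d^+)+\pi(d^+)/2=N(d^+)+s^+(d^+)-c(d^+).
\]
By Lemma~\ref{l:marginal}, $\E[s^+(d^+)]\le\E[(T+N)(d^+)]$. Hence
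$\Pi(C)\le2\,\E[G_C(T+2N)]\le\E[G_C(2T+4N)]$, where the last step uses
$C\ge0$. Apply Theorem~\ref{th:reduction}(ii).
\end{proof}

\section{Attaining the Benchmark}\label{s:lower}

Fix one buyer and a cost $C$, and write $G=G_C$. Let $v$ denote the random
weight $v(X,\cdot)$. The expected surplus from good $j$ alone, at value $w$,
is
\[
\rho_j(w):=\E_C[(w-C(\{j\}))^+].
\]
Since $C$ is nondecreasing, $\rho_j(w)$ equals $G$ at the weight
$S\mapsto w\ind_{j\in S}$. It is convex and nondecreasing in $w$.

\subsection{The Non-Top Goods}

In a \emph{fee mechanism} the buyer may pay a fee $t$ before seeing $C$, and
may then buy any set $S$ at the price $C(S)$. He enters when $G(v)\ge t$, and
the seller's profit is the fee. The best fee therefore yields
\[
\Fee(C):=\max_{t\ge0}\ t\,\PP[G(v)\ge t]\ \le\ \Pi(C).
\]

\begin{lemma}[Smaller Goods]\label{l:smaller}
Under the ranking $r_j=\rho_j$, for every $t\ge0$,
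\[
\PP[G(N/3)>t]\le\PP[G(v)>t]^2 .
\]
Consequently $\E[G(N/3)]\le2\,\Fee(C)$.
\end{lemma}

\begin{proof}
For $A\subseteq K$ put $v_A(S):=v(X,S\cap A)$ and $h(A):=G(v_A)$. Then $h$ is
nondecreasing, $h(A)$ depends only on the coordinates in $A$, and
$h(\{j\})=\rho_j(W_j)$. Let $\tau$ be the first index with
$h(\{1,\dots,\tau\})>t$, if there is one. Put $P=\{1,\dots,\tau-1\}$ and
$Q=\{\tau+1,\dots,k\}$. By independence, the probability that $\tau$ exists
and $h(Q)>t$ is
\[
\sum_l\PP[\tau=l]\ \PP[h(\{l+1,\dots,k\})>t]\le\PP[h(K)>t]^2 .
\]

We claim that $G(N/3)\le t$ outside this event. If $\tau$ does not exist,
then $G(N/3)\le h(K)\le t$. Otherwise $h(P)\le t$ and $h(Q)\le t$, and there
are two cases. If $J=\tau$, then $N\le v_P+v_Q$. If $J\ne\tau$, then $J$ lies
in $P$ or in $Q$, so $h(\{\tau\})\le h(\{J\})\le t$; here
$N\le v_P+v_{\{\tau\}}+v_Q$. In both cases $N/3$ is at most the average of
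three weights (one of them zero in the first case) at which $G\le t$.
Convexity and monotonicity of $G$ prove the claim.

Finally,
$\E[G(N/3)]\le\int_0^\infty\min\{1,\Fee(C)/t\}^2\,\mathrm dt=2\,\Fee(C)$.
\end{proof}

\subsection{The Top Good}

Put $\gamma_j:=\rho_j(\varphi_j)$. For every ranking,
$G(T)=\gamma_J\le\max_j\gamma_j$. Let $t$ be the smallest nonnegative number
with $\PP[\max_j\gamma_j>t]\le1/2$, and call good $j$ \emph{active} if
$\gamma_j>t$. Let $p_j(c)$ be the smallest $w$ in the support of $W_j$ at
which $j$ is active and $\varphi_j(w)>c$, with $p_j(c)=\infty$ if there is
none.

In the \emph{one-good mechanism} the buyer names a good $j$ before seeing
$C$, and may then buy it at the price $p_j(C(\{j\}))$. He never wants to buy
an inactive good. We may therefore let him name a best active good, if he has
one, and buy whenever his value is at least the price. Call the resulting
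profit $\One(C)$; it is at most $\Pi(C)$.

\begin{lemma}[Top Good]\label{l:top}
$\E[\max_j\gamma_j]\le2\,\Fee(C)+2\,\One(C)$.
\end{lemma}

\begin{proof}
We have $\PP[\max_j\gamma_j\ge t]\ge1/2$ and
$\gamma_j\le\rho_j(W_j)\le G(v)$. Hence $t\le2\,\Fee(C)$.

A finite price $p=p_j(c)$ satisfies $p\ge\varphi_j(p)>c$, so no sale makes a
loss. Both conditions defining $p$ are increasing conditions on
$\varphi_j(w)$, so equality holds in Lemma~\ref{l:virtual}(ii). Thus
\[
(p-c)\,\PP[W_j\ge p]=\E[(\varphi_j-c)^+\ind_{\gamma_j>t}].
\]
When $p=\infty$ there is no sale and the right side is zero. Averaging over
$c=C(\{j\})$ turns the right side into $\E[\gamma_j\ind_{\gamma_j>t}]$.

The event that no good other than $j$ is active has probability at least
$1/2$ and is independent of $X_j$. On this event the buyer names $j$ whenever
it is active. Therefore
$\One(C)\ge\frac12\sum_j\E[\gamma_j\ind_{\gamma_j>t}]$. Combine this with
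$\max_j\gamma_j\le t+\sum_j\gamma_j\ind_{\gamma_j>t}$.
\end{proof}

\subsection{Many Buyers}

\begin{proof}[Proof of Theorem \ref{th:C}]
The upper bounds follow from Proposition~\ref{p:upper}. For the lower bound,
let $\mathcal Y_i$ consist of the weights $N_i/3$ for all rankings of buyer
$i$. By Lemma~\ref{l:smaller}, Theorem~\ref{th:reduction}(i) applies with
$\theta=1/2$. It gives rankings for which
\begin{equation}\label{eq:N}
\Opt(N)\le6\,\Rev .
\end{equation}
Fix these rankings. By Lemma~\ref{l:top}, $\E[G_C(T_i)]\le4\,\Pi_i(C)$ for
every $C$. Applying Theorem~\ref{th:reduction}(i) again, with
$\mathcal Y_i=\{T_i\}$ and $\theta=1/4$, gives
\begin{equation}\label{eq:T}
\Opt(T)\le4\,\Rev .
\end{equation}
Thus $\Split\le\Opt(T)+\Opt(N)\le10\,\Rev$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:A}]
For an additive buyer $\varphi_i\le T_i+N_i$ under every ranking, because
$\varphi_{ij}\le W_{ij}$. Hence $\CRev\le\Split\le10\,\Rev$.
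\end{proof}

\section{The Gain over the Copies}\label{s:log}

\begin{proof}[Proof of Theorem \ref{th:B}]
We rank each buyer's goods by quantile. Let the $\xi_j$ be independent and
uniform on $[0,1]$, and let $U_j$ be $\PP[W_j>w]+\xi_j\PP[W_j=w]$ evaluated at
$w=W_j$. The $U_j$ are independent and uniform, and almost surely
$W_j=V_j(U_j)$, where $V_j(u):=\max\{w:\PP[W_j\ge w]\ge u\}$. By
Lemma~\ref{l:virtual}(iii),
\begin{equation}\label{eq:quantile}
u\,(V_j(u)-c)^+\le\E[(\varphi_j-c)^+]\qquad(0<u\le1,\ c\ge0).
\end{equation}
For fixed $\xi$ the scores $-U_j$ form a ranking. Proposition~\ref{p:upper},
averaged over $\xi$, gives $\Rev\le\Opt(T+N)$, where the top good has the
smallest $U_j$.

List a buyer's goods by increasing $U_j$, in positions $0,1,2,\dots$. Among
the goods with $U_j\le1/k$, let $A^1$ contain those in odd positions and
$A^2$ those in positive even positions. Define three vectors by
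\[
Y^0_j:=\varphi_j\ind_{U_j\le1/k}+W_j\ind_{U_j>1/k},\qquad
Y^a_j:=W_j\ind_{j\in A^a}\quad(a=1,2).
\]
Then $T+N\le Y^0+Y^1+Y^2$.

The coordinates of $Y^0$ are independent. Integrating \eqref{eq:quantile}
against $\mathrm du/u$ over $[1/k,1]$ gives
\[
\E[(Y^0_j-c)^+]\le(1+\ln k)\,\E[(\varphi_j-c)^+]
\le\E[((1+\ln k)\varphi_j-c)^+].
\]
By Lemma~\ref{l:convex}, $\Opt(Y^0)\le(1+\ln k)\,\CRev$.

We compare $Y^1$ and $Y^2$ with a vector $Z$ with independent coordinates.
Let $Z_j=V_j(u)$, where $u$ has density $ku$ on $[0,1/k]$, and let $Z_j=0$
with the remaining probability $1-1/(2k)$. By \eqref{eq:quantile},
$\E[(Z_j-c)^+]\le\E[(\varphi_j-c)^+]$, so $\Opt(Z)\le\CRev$.

If $A^a=A$, mapping each good of $A$ to its predecessor in the list gives an
injection $\iota:A\to K\setminus A$ with $U_{\iota(j)}<U_j$. By a union bound
over injections, the probability that $A^a=A$, given $U_j=u_j$ for $j\in A$,
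is at most $\prod_{j\in A}ku_j$. Let $V_A(u)$ be the vector with coordinates
$V_j(u_j)$ on $A$ and zero elsewhere. For every cost $C$,
\[
\E[G_C(Y^a)]\le\sum_{A\ne\emptyset}\int_{[0,1/k]^A}G_C(V_A(u))
\prod_{j\in A}(ku_j)\,\mathrm du\le2\,\E[G_C(Z)].
\]
Indeed, $\E[G_C(Z)]$ is the same sum with each term multiplied by
$(1-1/(2k))^{k-|A|}\ge1/2$. Lemma~\ref{l:exchange} now gives
$\Opt(Y^a)\le2\,\Opt(Z)\le2\,\CRev$. Adding the three bounds proves
$\Rev\le(\ln k+5)\,\CRev$.

For tightness take Example~\ref{ex:project}, in which every buyer gets at
most one good. There $\varphi=k\ind_{W=k}$ has mean $1$, so $\CRev/n\to1$ as
$n\to\infty$, by the law of large numbers. A buyer's value for a uniformly
random project is the average of his $k$ values. It has mean at least $\ln k$,
and variance at most $\E[W^2]/k\le2$. For large $k$, Chebyshev's inequality
shows that the admission price $\ln k-(\ln k)^{1/3}$ yields at least
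$\ln k-3(\ln k)^{1/3}$ per buyer.
\end{proof}

\section{A Polynomial-Time Mechanism}\label{s:alg}

In this section the buyers are additive, with values in $[0,1]$. Put $m=nk$,
and let $a(y)\in\{0,1\}^m$ be the oracle's answer for the weights $y$. For a
one-buyer mechanism, only the payment $s(x)$ and the vector $d(x)\in[0,1]^k$
of allocation probabilities matter for incentives. We call $d$ the
\emph{demand}. The mechanism is \emph{explicit} if, from stored numbers and
the oracle, we can compute in polynomial time the payment and the lottery
over sets for any report, and each of these sets is feasible when the other
buyers get nothing.

The plan is to find mechanisms with high revenue whose demands can be met
together. We put prices $\Phi_i(x)\in[0,B]^k$ on the demands, and raise them
wherever demand exceeds supply.

\subsection{One Round}

\begin{lemma}\label{l:round}
Let $B\ge1$ and $\delta>0$, and let each $\Phi_i$ map types to $[0,B]^k$. A
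randomized procedure finds explicit IC and IR mechanisms $(d_i,s_i)$ with
\[
\E\Big[\sum_i\big(s_i(X_i)-\Phi_i(X_i)\cdot d_i(X_i)\big)\Big]
\ge\tfrac1{10}\Rev-\Opt(\Phi)-\delta .
\]
Its number of operations, oracle calls, and evaluations of $\Phi$ is
polynomial in $m$, $B$, $1/\delta$, and the support size. Running the
resulting mechanisms requires no further evaluation of $\Phi$.
\end{lemma}

\begin{proof}
Put $Y:=(T+N)/4=\frac14T+\frac34(N/3)$. For any cost $C$ and the ranking of
Lemma~\ref{l:smaller}, convexity and Lemmas~\ref{l:smaller} and~\ref{l:top}
give
\begin{equation}\label{eq:mix}
\tfrac25\,\E[G_C(Y)]\le\tfrac45\,\Fee(C)+\tfrac15\,\One(C).
\end{equation}
We carry out the exchange argument with $\theta=2/5$, choosing the rankings in
order. Let $O_i:=\Opt(\beta_1Y_1,\dots,\beta_iY_i,\Phi_{i+1},\dots,\Phi_n)$
and $\delta':=\delta/(3n)$.

At step $i$, let $C$ be the cost generated by the weights $\beta_lY_l$ for
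$l<i$ and $\Phi_l$ for $l>i$. Draw and store $L$ independent samples of these
weights, and let $\hat C$ be uniform over the $L$ resulting cost functions.
For $z\in[0,B]^k$, the quantity $\max_S(z(S)-C(S))$ lies in $[0,kB]$ and is
$1$-Lipschitz in the $\ell_1$ norm. Apply Hoeffding's inequality on a grid
with $O(kB/\delta')$ points per coordinate. For a polynomial $L$ it gives
\[
\E\Big[\sup_{z\in[0,B]^k}|G_C(z)-G_{\hat C}(z)|\Big]\le\delta' .
\]

Give buyer $i$ the ranking of Lemma~\ref{l:smaller} for $\hat C$. Choose a fee
by testing the multiples of $\delta'/2$ in $[0,k]$ on polynomially many
samples of $G_{\hat C}(X_i)$. By Hoeffding's inequality, its expected profit
is at least $\Fee(\hat C)-\delta'$. Let $(d_i,s_i)$ be the mixture of this fee
mechanism and the one-good mechanism for $\hat C$, with probabilities $4/5$
and $1/5$.

This mechanism is explicit. For each stored sample, the oracle gives
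$M(\emptyset)$ when buyer $i$ has zero weights, and $M(\{j\})$ when he has a
weight above $mB$ on $j$ alone. When his weights are his values, it gives his
best set $S$ together with $M(S)$. Only sets of finite cost are ever sold.

If $S$ is the set sold, then
$s_i-\Phi_i(S)=(s_i-\hat C(S))-(\Phi_i(S)-\hat C(S))$. By \eqref{eq:mix}, the
expectation of this is at least that of
$\frac25G_{\hat C}(Y_i)-G_{\hat C}(\Phi_i)$, less $\delta'$. Replacing
$\hat C$ by $C$ loses at most $2\delta'$ more. By \eqref{eq:slot}, we obtain
\[
\E[s_i-\Phi_i\cdot d_i]\ge\E[O_i-O_{i-1}]-3\delta' .
\]
Sum over $i$. We have $O_0=\Opt(\Phi)$. By \eqref{eq:thin} and
Proposition~\ref{p:upper}, $O_n\ge\frac1{10}\Opt(T+N)\ge\frac1{10}\Rev$,
whichever rankings were chosen.
\end{proof}

\subsection{The Mechanism}

\begin{proof}[Proof of Theorem \ref{th:D}]
Assume $\varepsilon\le1$, and put
\[
\delta=\varepsilon/4,\qquad\kappa=\varepsilon/(8m^2),\qquad
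B=4(m+1)/\kappa^2,\qquad R=\lceil2mB/\delta\rceil^2 .
\]
All the randomness below is internal to the mechanism, and is not shown to
the buyers before they report.

\emph{Step 1: Balancing demand and supply.} Start with $\Phi^1=0$. In round
$\tau=1,\dots,R$, apply Lemma~\ref{l:round} to $\Phi^\tau$ to get
$(d_i^\tau,s_i^\tau)$. Then draw a fresh type profile $x^\tau$, store
$\Phi^\tau(x^\tau)$, and define for every type $x$ of buyer $i$
\begin{align*}
\hat y_i^\tau(x)&:=a_i\big(\Phi_i^\tau(x),\Phi_{-i}^\tau(x^\tau_{-i})\big),\\
\Phi_i^{\tau+1}(x)&:=\text{the projection onto $[0,B]^k$ of }\
\Phi_i^\tau(x)+\tfrac{B}{\sqrt R}\big(d_i^\tau(x)-\hat y_i^\tau(x)\big).
\end{align*}
These functions are not tabulated. To evaluate $\Phi_i^\tau(x)$ we run the
recursion for the single type $x$, which takes polynomial time. Let the
\emph{supply} $y_i^\tau(x)$ be the mean of $\hat y_i^\tau(x)$ over $x^\tau$.
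Then $\sum_i\E[\Phi_i^\tau(X_i)\cdot y_i^\tau(X_i)]=\Opt(\Phi^\tau)$.

Fix $i,j,x$, and write $g^\tau$ for the coordinate of $d^\tau-\hat y^\tau$ and
$\eta=B/\sqrt R$. For $b\in[0,B]$,
\[
(\Phi^{\tau+1}-b)^2\le(\Phi^\tau-b)^2-2\eta(b-\Phi^\tau)g^\tau+\eta^2 .
\]
Summing over $\tau$ and taking $b\in\{0,B\}$ gives
\begin{equation}\label{eq:regret}
B\Big(\sum_\tau g^\tau\Big)^{+}\le\sum_\tau\Phi^\tau g^\tau+B\sqrt R .
\end{equation}
The terms $\hat y^\tau-y^\tau$ are martingale differences in $[-1,1]$, so
their sum has expected absolute value at most $\sqrt R$.

Let bars denote averages over the rounds, and define the \emph{shortfall}
\[
\Delta:=\sum_{i,j}\E\big[(\bar d_{ij}(X_i)-\bar y_{ij}(X_i))^+\big],
\]
where the expectation includes the randomness of this step. Divide
\eqref{eq:regret} by $R$, take expectations, sum over $i$ and $j$, and apply
Lemma~\ref{l:round}. This gives
\[
\E\Big[\sum_i\bar s_i(X_i)\Big]-B\Delta
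\ge\tfrac1{10}\Rev-\delta-\frac{2mB}{\sqrt R}\ge\tfrac1{10}\Rev-2\delta .
\]
By IR the total payment is at most $m$. Therefore
\begin{equation}\label{eq:balanced}
\E\Big[\sum_i\bar s_i(X_i)\Big]\ge\tfrac1{10}\Rev-2\delta
\qquad\text{and}\qquad\Delta\le\frac{m+1}{B}=\frac{\kappa^2}{4}.
\end{equation}

\emph{Step 2: A tentative allocation.} Given the reports $x_i$, estimate each
$\bar y_i(x_i)$ by sampling rounds and opposing types, independently for each
buyer. With polynomially many samples, the estimate $\tilde y_i$ is within
$\kappa/2$ in every coordinate, except with probability $\kappa/(2n)$.
\emph{Flag} buyer $i$ if $\bar d_{ij}(x_i)>\tilde y_{ij}+\kappa$ for some $j$.
If no buyer is flagged, choose $a(\Phi^\tau(x))$ for a uniformly random
$\tau$. If exactly one is flagged, give him a set drawn from his averaged
mechanism, and give the others nothing. Otherwise allocate nothing.

Fix buyer $i$ and any report $x_i$, and let the others be truthful. A flag
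requires either a bad estimate or a coordinate where demand exceeds supply by
more than $\kappa/2$. By Markov's inequality and \eqref{eq:balanced}, some
other buyer is flagged with probability at most
$\kappa/2+2\Delta/\kappa\le\kappa$. If $i$ is flagged, the rule for him alone
gives him $j$ with probability $\bar d_{ij}(x_i)$. If he is not flagged and
his estimate is good, the rule $a(\Phi^\tau)$ gives him $j$ with probability
$\bar y_{ij}(x_i)\ge\bar d_{ij}(x_i)-3\kappa/2$. Subtracting the two failure
probabilities, he gets $j$ with probability at least
$\E[\bar d_{ij}(x_i)]-3\kappa$.

Now modify the rule: with probability $4m\kappa$, choose instead a uniformly
random pair $(i,j)$ and allocate it alone, if that is feasible. Let
$p_{ij}(x_i)$ be the resulting probability that $i$ gets $j$, and put
$t_{ij}(x_i):=(1-4m\kappa)\,\E[\bar d_{ij}(x_i)]$. For a pair that is not
feasible alone, both are zero. For every other pair and \emph{every} report,
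\[
p_{ij}(x_i)\ge t_{ij}(x_i)+\kappa .
\]

\emph{Step 3: Exact incentives.} Keep each tentatively allocated pair with
probability $t/p$, using fresh randomness, where $t=t_{ij}(x_i)$ and
$p=p_{ij}(x_i)$. The outcome is feasible, by downward closure. Charge buyer
$i$ the amount $(1-4m\kappa)\bar s_i(x_i)$. He then receives $j$ with
probability exactly $t_{ij}(x_i)$. His interim allocation and payment are thus
a mixture of those of IC and IR mechanisms and the null mechanism, so IC and
IR hold exactly. By \eqref{eq:balanced}, the revenue is at least
$\frac1{10}\Rev-2\delta-4m^2\kappa=\frac1{10}\Rev-\varepsilon$.

It remains to toss a coin with bias $t/p$. We can toss coins with biases $t$
and $p$ in polynomial time, by rerunning Steps 1 and 2 with simulated
opponents. From these we get a coin with bias $b=(1-p+t)/2\le(1-\kappa)/2$.
Huber (2016) shows that, given a coin of unknown bias $b$ with
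$2b\le1-\kappa$, one can toss a coin of bias exactly $2b$ using $O(1/\kappa)$
tosses in expectation. Its complement has bias $p-t$. Now repeatedly choose
one of the two coins with biases $t$ and $p-t$ at random and toss it, until
heads appears. The heads comes from the first coin with probability $t/p$, and
the expected number of repetitions is $2/p\le2/\kappa$.
\end{proof}

\section{Additional Results}\label{s:additional}

\subsection{Revenue Monotonicity}

Raising a buyer's values can lower the optimal revenue (Hart and Reny 2015).
The drop is bounded for one buyer (Rubinstein and Weinberg 2015), and for
buyers linked by supplies (Yao 2018; Cai, Chen, and Wu 2023). It is in fact
bounded under every downward-closed constraint.

\begin{proposition}\label{p:monotone}
Consider two markets with the same $\F$, and use primes for the second.
Suppose that each buyer's two types can be coupled so that
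$v_i(X_i,S)\le v_i'(X_i',S)$ for all $S$. Then $\Rev\le32\,\Rev'$. If the
buyers in the first market are additive, then $\Rev\le10\,\Rev'$.
\end{proposition}

\begin{proof}
Fix a buyer and a cost $C$. Since $G_C$ is nondecreasing,
$\Fee(C)\le\Fee'(C)$. By Lemma~\ref{l:virtual}(iii),
$\E[(\varphi_j-c)^+]\le\E[(\varphi_j'-c)^+]$ for $c\ge0$. Lemma~\ref{l:convex},
applied to $y\mapsto\max_j\rho_j(y_j)$, then gives
$\E[\max_j\gamma_j]\le\E[\max_j\gamma_j']$. Hence $\E[G_C(T)]\le4\,\Pi'(C)$
for every ranking, and $\E[G_C(N/3)]\le2\,\Pi'(C)$ for the ranking of
Lemma~\ref{l:smaller}. Applying Theorem~\ref{th:reduction}(i) in the second
market gives \eqref{eq:N} and \eqref{eq:T} with $\Rev'$ on the right. Now use
Proposition~\ref{p:upper}.
\end{proof}

\subsection{Cartels}

Take any downward-closed market with one independent value per bidder, and
divide the bidders into cartels that pool their information and their money.
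Each cartel acts as one additive buyer, and the original market is its market
of copies.\footnote{Smaller cartels are padded with goods that can never be
allocated.} By Theorem~\ref{th:A}, a seller who knows the division can keep at
least $10\%$ of Myerson's revenue, however many and however large the cartels
are.

\section{Open Problems}\label{s:open}

Our results leave several questions.

\begin{enumerate}
\item What is the best constant in Theorem~\ref{th:A}? By
Example~\ref{ex:less} it lies between $1/10$ and $19/20$.

\item The mechanism of Theorem~\ref{th:D} is efficient, but it is not simple.
Is there one with a constant guarantee and a description as short as
Myerson's?

\item Can the additive error in Theorem~\ref{th:D} be removed, with a running
time polynomial in the length of the input? Does an approximate welfare oracle
suffice?

\item For subadditive buyers our lower bound is nonconstructive. Which queries
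suffice to make it algorithmic?
\end{enumerate}

\appendix
\section{Appendix}

\subsection{Virtual Values}\label{a:virtual}

Let $H$ be the least concave function on $[0,1]$ that lies above $(0,0)$ and
the points $(\PP[W\ge p],\,p\,\PP[W\ge p])$, for $p$ in the support. It is
piecewise linear, and its endpoints and breakpoints are among these points.
Define $\varphi(w)$ as the positive part of the slope of $H$ on
$(\PP[W>w],\PP[W\ge w])$.

\begin{proof}[Proof of Lemma \ref{l:virtual}]
(i) Monotonicity follows from concavity. Let $[u_1,u_2]$ be the maximal linear
piece containing the interval of $w$. Then $H(u_2)=u_2p$ for a support point
$p\le w$, and $H(u_1)\ge u_1p$. So the slope is at most $p\le w$.

(ii) Integrating the slope gives
$p\,\PP[W\ge p]\le H(\PP[W\ge p])\le\E[\varphi(W)\ind_{W\ge p}]$. Under the
stated condition, $\PP[W\ge p]$ is a breakpoint or equals $1$, and all slopes
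to its left are positive. Both inequalities are then equalities.

(iii) It suffices to maximize over support points, and for these (ii) gives
$(p-c)\PP[W\ge p]\le\E[(\varphi(W)-c)^+]$. Equality holds at the smallest $p$
with $\varphi(p)>c$. If there is no such $p$, both sides of (iii) vanish.
\end{proof}

\subsection{Duality}\label{a:dual}

\begin{proof}[Proof of Lemma \ref{l:dual}]
The inequalities follow from the definition of a certificate, by maximizing
pointwise over allocations.

For the equalities, each problem is a feasible and bounded linear program. Its
variables are the allocation probabilities (on sets of finite cost, in the
second problem) and the unrestricted interim payments. Move the constraints
\eqref{eq:ic} into the objective with optimal multipliers. By strong duality,
the maximum of the resulting Lagrangian equals the value of the program. As
this is finite, every payment has coefficient zero.

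Consequently, a buyer's expected payment plus his weighted constraint slacks
is a linear function of $q$ alone. Write it as
$\E[\sum_Sq(X,S)\Phi(X,S)]$. We have $\Phi(x,\emptyset)=0$, because every type
values $\emptyset$ at zero. For an IC and IR pair the slacks are nonnegative,
so $\Phi$ is a certificate. The maximum of the Lagrangian over allocation
rules is $\Opt(\Phi)$ in the first problem and $\E[G_C(\Phi)]$ in the second.
\end{proof}

\subsection{Summary of Results}

Every entry holds for all downward-closed constraints and any number of
buyers.

\begin{center}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|l|c|c|l|}
\hline
 & additive & subadditive & \\ \hline\hline
$\Rev/\CRev$ & $[\frac1{10},\ \ln k+5]$ & --- & Th.~\ref{th:A}, \ref{th:B}\\ \hline
$\Rev/\Split$ & $[\frac1{10},\ 1]$ & $[\frac1{10},\ 4]$ & Th.~\ref{th:C}\\ \hline
polynomial-time revenue & $\ge\frac1{10}\Rev-\varepsilon$ & --- & Th.~\ref{th:D}\\ \hline
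$\Rev'/\Rev$ after values rise & $\ge\frac1{10}$ & $\ge\frac1{32}$ & Pr.~\ref{p:monotone}\\ \hline
\end{tabular}
\end{center}

\section*{References}
\addcontentsline{toc}{section}{References}
\begin{list}{}{\leftmargin 1.8em \itemindent -1.8em \itemsep 0pt}\small
\item Alaei, S. (2014), ``Bayesian Combinatorial Auctions: Expanding Single
Buyer Mechanisms to Many Buyers,'' \emph{SIAM Journal on Computing} 43.
\item Alaei, S., H. Fu, N. Haghpanah, and J. Hartline (2013), ``The Simple
Economics of Approximately Optimal Auctions,'' \emph{FOCS}.
\item Babaioff, M., N. Immorlica, and R. Kleinberg (2007), ``Matroids,
Secretary Problems, and Online Mechanisms,'' \emph{SODA}.
\item Babaioff, M., N. Immorlica, B. Lucier, and S. M. Weinberg (2020), ``A
Simple and Approximately Optimal Mechanism for an Additive Buyer,''
\emph{Journal of the ACM} 67.
\item Bergemann, D., Y. Cai, K. Wang, J. Wu, and R. Xu (2026), ``Second-Best
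Trade Is Half Efficient in Multidimensional Markets,'' arXiv 2611.14489.
\item Bhawalkar, K., M. Mertzanidis, D. Mohan, and A. Psomas (2024),
``Mechanism Design via the Interim Relaxation,'' preprint.
\item Cai, Y., Z. Chen, and J. Wu (2023), ``Simultaneous Auctions Are
Approximately Revenue-Optimal for Subadditive Bidders,'' \emph{FOCS}.
\item Cai, Y., C. Daskalakis, and S. M. Weinberg (2012), ``Optimal
Multi-Dimensional Mechanism Design: Reducing Revenue to Welfare
Maximization,'' \emph{FOCS}.
\item Cai, Y., N. Devanur, and S. M. Weinberg (2016), ``A Duality Based
Unified Approach to Bayesian Mechanism Design,'' \emph{STOC}.
\item Cai, Y., A. Oikonomou, and M. Zhao (2022), ``Computing Simple
Mechanisms: Lift-and-Round over Marginal Reduced Forms,'' \emph{STOC}.
\item Cai, Y. and M. Zhao (2017), ``Simple Mechanisms for Subadditive Buyers
via Duality,'' \emph{STOC}.
\item Cai, Y. and M. Zhao (2019), ``Simple Mechanisms for Profit Maximization
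in Multi-Item Auctions,'' \emph{EC}.
\item Chawla, S., J. Hartline, and R. Kleinberg (2007), ``Algorithmic Pricing
via Virtual Valuations,'' \emph{EC}.
\item Chawla, S., J. Hartline, D. Malec, and B. Sivan (2010),
``Multi-Parameter Mechanism Design and Sequential Posted Pricing,''
\emph{STOC}.
\item Chawla, S., D. Malec, and B. Sivan (2015), ``The Power of Randomness in
Bayesian Optimal Mechanism Design,'' \emph{Games and Economic Behavior} 91.
\item Chawla, S. and J. B. Miller (2016), ``Mechanism Design for Subadditive
Agents via an Ex Ante Relaxation,'' \emph{EC}.
\item Dughmi, S., J. Hartline, R. Kleinberg, and R. Niazadeh (2021),
``Bernoulli Factories and Black-Box Reductions in Mechanism Design,''
\emph{Journal of the ACM} 68.
\item Eden, A., M. Feldman, O. Friedler, I. Talgam-Cohen, and S. M. Weinberg
(2017), ``The Competition Complexity of Auctions: A Bulow--Klemperer Result
for Multi-Dimensional Bidders,'' \emph{EC}.
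\item Elkind, E. (2007), ``Designing and Learning Optimal Finite Support
Auctions,'' \emph{SODA}.
\item Giannakopoulos, Y. and J. Hahn (2026), ``On the Power of Determinism in
Multi-Item Auctions,'' arXiv 2609.35711.
\item Hart, S. and N. Nisan (2017), ``Approximate Revenue Maximization with
Multiple Items,'' \emph{Journal of Economic Theory} 172; arXiv 1204.1846.
\item Hart, S. and P. J. Reny (2015), ``Maximal Revenue with Multiple Goods:
Nonmonotonicity and Other Observations,'' \emph{Theoretical Economics} 10.
\item Hoffmann-J{\o}rgensen, J. (1974), ``Sums of Independent Banach Space
Valued Random Variables,'' \emph{Studia Mathematica} 52.
\item Huber, M. (2016), ``Nearly Optimal Bernoulli Factories for Linear
Functions,'' \emph{Combinatorics, Probability and Computing} 25.
\item Jin, Y. and P. Lu (2026), ``Benchmark-Tight Approximation Ratio of
Simple Mechanism for a Unit-Demand Buyer,'' arXiv 2606.10169.
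\item Kleinberg, R. and S. M. Weinberg (2012), ``Matroid Prophet
Inequalities,'' \emph{STOC}.
\item Kothari, P., D. Mohan, A. Schvartzman, S. Singla, and S. M. Weinberg
(2019), ``Approximation Schemes for a Unit-Demand Buyer with Independent Items
via Symmetries,'' \emph{FOCS}.
\item Li, X. and A. C.-C. Yao (2013), ``On Revenue Maximization for Selling
Multiple Independently Distributed Items,'' \emph{PNAS} 110.
\item Myerson, R. B. (1981), ``Optimal Auction Design,'' \emph{Mathematics of
Operations Research} 6.
\item Rubinstein, A. (2016), ``Beyond Matroids: Secretary Problem and Prophet
Inequality with General Constraints,'' \emph{STOC}.
\item Rubinstein, A. and S. M. Weinberg (2015), ``Simple Mechanisms for a
Subadditive Buyer and Applications to Revenue Monotonicity,'' \emph{EC}.
\item Yao, A. C.-C. (2015), ``An $n$-to-1 Bidder Reduction for Multi-Item
Auctions and Its Applications,'' \emph{SODA}.
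\item Yao, A. C.-C. (2018), ``On Revenue Monotonicity in Combinatorial
Auctions,'' \emph{SAGT}.
\item Zinkevich, M. (2003), ``Online Convex Programming and Generalized
Infinitesimal Gradient Ascent,'' \emph{ICML}.
\end{list}

\end{document}
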